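\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\ind}{\hspace*{5mm}}
\newcommand{\alg}[2]{\begin{center}\fbox{\begin{minipage}{0.96\columnwidth}\begin{center}\underline{\textsc{#1}}\end{center}#2\end{minipage}}\end{center}}

\title{Approximately Counting and Sampling Colorings of Almost All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C(G)$ be the number of proper $q$-colorings of a graph $G$. We ask how few colors suffice to estimate $C(G)$, and to generate a nearly uniform coloring, when $G$ is a typical graph on $n$ vertices. Earlier algorithms either need more colors than the maximum degree, which is about $n/2$, or apply to random graphs of constant degree. We solve both problems for almost all graphs whenever $q\ge(1+\epsilon)n/\log_2 n$, and we prove the corresponding result for $\mathcal{G}(n,p)$ with constant $p$. The error can be any $\delta\ge n^{-c\log n}$, and the running time is polynomial in $n$ and $1/\delta$. Up to the factor $1+\epsilon$, this is the number of colors used by the greedy algorithm. A sampler with a leading constant below $1$ would solve Karp's 1976 problem on independent sets in random graphs.

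The algorithm is an importance sampler that fills the color classes one vertex at a time. Each choice is guided by a recursion of constant depth. The analysis rests on the fact that a vertex removed by the recursion has fresh random edges, so that the errors of the deeper calls cancel.
\end{abstract}

\section{Introduction}

Given a graph $G$ and an integer $q$, a \emph{proper $q$-coloring} assigns one of $q$ colors to each vertex so that adjacent vertices receive different colors. Counting proper colorings and sampling one uniformly are central problems in approximate counting. For graphs of maximum degree $\Delta$, Jerrum \cite{jerrum} solved both when $q>2\Delta$, and Vigoda \cite{vigoda} when $q>11\Delta/6$. Recent preprints reach roughly $(1+1/e)\Delta$ \cite{yang} and then $\Delta+2$ \cite{delta2}. This is essentially the limit in the worst case, since approximate counting is NP-hard for even $q<\Delta$ \cite{gsv}.

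Random graphs can be colored with far fewer than $\Delta$ colors, and it is a long-standing question whether their colorings can also be sampled with so few. Let $\mathcal{G}(n,p)$ be the random graph in which each edge is present independently with probability $p$. A statement holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. For $p=1/2$ this means that it holds for \emph{almost all graphs}.

Work on the question has concentrated on $\mathcal{G}(n,d/n)$ with $d$ fixed, beginning with Dyer, Flaxman, Frieze and Vigoda \cite{dffv}. Efthymiou \cite{efth} gave a sampler for $q\ge(1+\epsilon)d$, and rapid mixing of the Glauber dynamics was studied in \cite{ehsv,liyang}. Very recently, Galanis and Zhang \cite{gz} obtained a sampler for $q\ge d/\log d$ and large fixed $d$. In these results the number of colors is bounded or grows very slowly, and the graph is locally a tree.

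We consider the dense case, where $p$ is a constant. Put $b=1/(1-p)$. The greedy algorithm uses $(1+o(1))n/\log_b n$ colors \cite{gm}, and the chromatic number is asymptotically half of that \cite{boll}. For sampling, however, we know of no result better than the worst-case bound $\Delta+2=(1+o(1))pn$. This leaves a gap of order $\log n$ between finding one coloring and finding a random one.

\subsection{Our Results and Techniques}

We close this gap.

\begin{theorem}[Main Result]\label{main}
Fix $\epsilon\in(0,1)$ and a rational\footnote{Rationality only serves to keep the arithmetic exact. The condition $q\le 2n$ loses nothing, as larger $q$ are covered by \cite{jerrum}.} $p\in(0,1)$. There are a constant $c>0$ and a randomized algorithm with the following property. Let
\[(1+\epsilon)\frac{n}{\log_b n}\le q\le 2n .\]
Then w.h.p.\ $G\in\mathcal{G}(n,p)$ is such that, for every $\delta\in[n^{-c\log n},1)$, the algorithm
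\begin{enumerate}
\item outputs a coloring whose law is within total variation distance $\delta$ of the uniform distribution on the proper $q$-colorings of $G$, and
\item outputs a number that lies in $[(1-\delta)C(G),(1+\delta)C(G)]$ with probability at least $3/4$.
\end{enumerate}
The running time is $n^{O(1/\epsilon)}\delta^{-O(1)}$.
\end{theorem}

A proper coloring with $(1-\epsilon)n/\log_b n$ colors contains an independent set of size at least $(1+\epsilon)\log_b n$. Whether such a set can be found in polynomial time has been open since Karp \cite{karp}. So the constant in the sampling result cannot be improved without solving that problem.

The theorem covers every inverse polynomial error. It is slightly weaker than a fully polynomial randomized approximation scheme in the strict sense, because it excludes $\delta<n^{-c\log n}$. We also note that $C(G)$ is determined to within a factor $1+o(1)$ by the number of edges (Lemma~\ref{profiles}). That estimate cannot be made more accurate on demand, and it produces no coloring.

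Our starting point is the method of F\"urer and Kasiviswanathan \cite{fk} for counting embeddings into a random graph, which builds on Rasmussen's estimator for the permanent \cite{ras}. They embed a template in stages and output the inverse of the probability of the embedding found. Every stage sees edges that no earlier stage has examined, so the variance can be bounded one stage at a time, on average over the graph. A second moment estimate then carries the bound over to almost all graphs.

A coloring is an embedding of a disjoint union of cliques into the complement of $G$. These cliques have order $\log n$, and their decomposition theorem does not apply. More seriously, a late stage may have only $n^{\Theta(\epsilon)}$ candidates. With uniform choices one then expects a relative variance of $n^{-\Theta(\epsilon)}$ per stage, whereas their argument needs about $1/n$. We therefore weight each candidate by an estimate of its number of completions. This look-ahead examines the whole graph, so the later stages no longer see fresh edges.

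The main step is to recover the fresh edges inside the look-ahead. We express the required ratios of counts exactly in terms of ratios for instances with a few vertices removed. The errors made on a smaller instance are independent of the edges at a removed vertex, and the recursion is arranged so that they are summed against centered functions of those edges. Each level then reduces the error by a factor $n^{-\Omega(\epsilon)}$, and constant depth suffices. We stop when every class lacks one vertex, and finish with a random perfect matching.

Several ingredients come from elsewhere. Truncated recursions for marginal probabilities are due to Weitz \cite{weitz} and, for colorings, to Gamarnik and Katz \cite{gk}. Liebenau and Wormald \cite{lw} turn crude bounds on ratios of counts into precise ones by a contraction. The use of a planted distribution follows Achlioptas and Coja-Oghlan \cite{aco}, and completing an embedding by a matching goes back to Alon and F\"uredi \cite{af}. Our second moment calculation is an easy relative of Heckel's \cite{heckel}.

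\paragraph{Organization.} Section~\ref{defs} fixes notation. Section~\ref{scheme} describes the algorithm and derives Theorem~\ref{main} from the accuracy of the look-ahead, which is proved in Section~\ref{accuracy}. Section~\ref{concl} lists open problems. The second moment calculation is in Appendix~\ref{app}.

\section{Definitions and Notation}\label{defs}

Throughout, $p,\epsilon,q$ are as in Theorem~\ref{main}, $n$ is large, and implicit constants may depend on $p$ and $\epsilon$. We write $(x)_t=x(x-1)\cdots(x-t+1)$, and $\avg$ for the arithmetic mean over a finite set. A quantity is \emph{negligible} if it is at most $\exp(-n^{c'})$ for a constant $c'>0$. We use the parameters
\[k=(1-\epsilon/4)\log_b n,\qquad \eta=n^{-\epsilon/20},\qquad \rho=\eta^{1/2},\qquad r=\lceil160/\epsilon\rceil .\]

\paragraph{Graph Notation.} The graph $G$ has vertex set $\{1,\dots,n\}$ and $m$ edges. We put $N=\binom n2$ and $C=C(G)$. For distinct vertices $u,v$ let
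\[\kappa(u,v)=\begin{cases}b&\text{if $uv$ is not an edge,}\\0&\text{if $uv$ is an edge.}\end{cases}\]
In $\mathcal{G}(n,p)$ these variables are independent and have mean $1$.

\begin{definition}[Profile]
A \emph{profile} is a vector $s=(s_1,\dots,s_q)$ of nonnegative integers with sum $n$. It is \emph{regular} if $\max_a s_a\le k$. Let $C_s$ be the number of proper colorings in which each color $a$ is used $s_a$ times.
\end{definition}

Write $s!=\prod_a s_a!$ and $T(s)=\sum_a\binom{s_a}2$, and define
\begin{equation}\label{cbar}
\bar C_s=\E[C_s\mid m]=\frac{n!}{s!}\cdot\frac{(N-m)_{T(s)}}{(N)_{T(s)}},\qquad \bar C=\sum_s\bar C_s,\qquad \nu(s)=\bar C_s/\bar C .
\end{equation}
One can sample from $\nu$ in polynomial time. It suffices to run a dynamic program over the colors that records the partial sums of $s_a$ and $\binom{s_a}2$.

\begin{definition}[Slots and Prefixes]
Given a profile $s$, color $a$ owns a \emph{class} of $s_a$ \emph{slots}. The color of slot $x$ is $a(x)$. One slot of each nonempty class is designated \emph{final}, and the other slots are listed in a fixed order. A \emph{prefix} is an injection from an initial segment of this list to the vertices. It is \emph{complete} if it fills all non-final slots. A map from slots to vertices is \emph{proper} if slots of the same color go to non-adjacent vertices. The number of proper bijections that extend a prefix $\varphi$ is denoted by $\ext(\varphi)$.
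\end{definition}

Thus $\ext(\emptyset)=s!\,C_s$. If $\varphi$ is complete and proper, then $\ext(\varphi)$ is the number of perfect matchings in a bipartite graph between the unused vertices and the final slots.

\paragraph{Randomization.} Expectations over the coins of the algorithm are written $\E_{\mathcal A}$. Plain $\E$ and $\Pr$ refer to $\mathcal{G}(n,p)$. We use Azuma's inequality and the following two known results.

\begin{theorem}[Jerrum, Sinclair and Vigoda \cite{jsv}]\label{jsv}
For an $n$-vertex bipartite graph, one can estimate the number of perfect matchings within a factor $1\pm\delta$, with failure probability $\delta'$, in time polynomial in $n$, $1/\delta$ and $\log(1/\delta')$. If a perfect matching exists, one can also sample one within total variation distance $\delta$ of uniform in time polynomial in $n$ and $1/\delta$.
\end{theorem}

\begin{lemma}[Bernstein's Inequality, Restated]\label{bern}
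Let $\zeta_i$ be independent random variables with $\sum_i\E|\zeta_i|\le A$ and $|\zeta_i|\le\eta^4A$. Then $|\sum_i(\zeta_i-\E\zeta_i)|\le\eta A$, except with probability at most $2\exp(-\eta^{-2}/4)$.
\end{lemma}

\section{Approximation Scheme for Counting Colorings}\label{scheme}

Fix a profile $s$ and an incomplete prefix $\varphi$. Let $U_0$ be the set of unused vertices and $X_0$ the set of unfilled slots. To choose the next vertex we compare weighted counting problems that differ slightly from the problem of extending $\varphi$.

\begin{definition}[Instance]
A \emph{tilt} is a triple $(v,S,t)$, where $v\in U_0$, $S$ is a set of slots of one color, and $0\le t\le n$. We write $(v,a,t)$ when $S$ is the whole class of color $a$. An \emph{instance} $I=(U,X,\T)$ consists of sets $U\subseteq U_0$ and $X\subseteq X_0$ of equal size, and a set $\T$ of tilts whose vertices are distinct and lie outside $U$. Its \emph{depth} is $|U_0|-|U|$.
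\end{definition}

Given $\T$, the weight of placing a vertex $u$ in a slot $x$ is
\[g_x(u)=\prod_{\substack{y\notin X_0\\ a(y)=a(x)}}\kappa(\varphi(y),u)\prod_{\substack{(v,S,t)\in\T\\ x\in S,\ u\le t}}\kappa(v,u).\]
The weight of a bijection $\sigma:X\to U$, and the \emph{value} of the instance, are
\[\omega(\sigma)=\prod_{x\in X}g_x(\sigma x)\prod_{\substack{\{x,y\}\subseteq X\\ a(x)=a(y)}}\kappa(\sigma x,\sigma y),\qquad Y(I)=\avg_\sigma\omega(\sigma).\]
Each $\omega(\sigma)$ is a product of variables $\kappa$ over distinct pairs, so $\E[\omega(\sigma)]=1$. Let $Y_0=Y(U_0,X_0,\emptyset)$. Then
\begin{equation}\label{root}
\ext(\varphi)=\one[\varphi\text{ is proper}]\cdot K_\varphi\cdot Y_0,
\end{equation}
where $K_\varphi>0$ does not depend on $G$.

The algorithm uses only tilts of whole classes, and we omit $\T$ from the notation when it does not change. Let $x_*$ be the first slot of $X$ and $u_*$ the first vertex of $U$. We consider three kinds of ratios:
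\begin{align*}
\alpha(U,X,v,a)&=Y(U,X,\T+(v,a,n))\,/\,Y(U,X,\T) &&(|U|=|X|),\\
\beta(U,X,x)&=Y(U,X-x)\,/\,Y(U,X-x_*) &&(|X|=|U|+1),\\
\gamma(U,X,u)&=Y(U-u,X)\,/\,Y(U-u_*,X) &&(|U|=|X|+1).
\end{align*}
In the first line, $v$ lies outside $U$ and is not the vertex of a tilt in $\T$. Here and below, a quotient with denominator zero is read as $1$. Put
\begin{align*}
R_x(U,X,v)&=g_x(v)\,\alpha(U,X-x,v,a(x))\,\beta(U,X,x),\\
S_u(U,X,x)&=g_x(u)\,\alpha(U-u,X,u,a(x))\,\gamma(U,X,u).
\end{align*}

\begin{lemma}\label{ident}
Suppose that all instances involved have positive value. Then
\begin{align}
\alpha(U,X,v,a)&=\prod_{u\in U}\bigl(1+(\kappa(v,u)-1)\pi_u\bigr),\qquad
\pi_u=\frac{\sum_{x\in X,\,a(x)=a}R_x(U-u,X,u)}{\sum_{x\in X}R_x(U-u,X,u)},\label{eqa}\\
\gamma(U,X,u)&=\frac{\sum_{x\in X}R_x(U',X,u_*)}{\sum_{x\in X}R_x(U',X,u)},\qquad U'=U-u-u_*,\quad u\ne u_*,\label{eqg}\\
\beta(U,X,x)&=\frac{\sum_{u\in U}S_u(U,X',x_*)}{\sum_{u\in U}S_u(U,X',x)},\qquad X'=X-x-x_*,\quad x\ne x_*.\label{eqb}
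\end{align}
In \eqref{eqa}, the quotient $\pi_u$ is evaluated with the tilts $\T+(v,a,u-1)$.
\end{lemma}

\begin{proof}
Splitting the bijections according to the slot of $v$, or according to the vertex in slot $x$, gives
\begin{align}
Y(U+v,X,\T)&=\avg_{x\in X}\ g_x(v)\,Y(U,X-x,\T+(v,a(x),n)),\label{row}\\
Y(U,X+x,\T)&=\avg_{u\in U}\ g_x(u)\,Y(U-u,X,\T+(u,a(x),n)).\label{col}
\end{align}
The terms of \eqref{row} equal $Y(U,X-x_*)R_x(U,X,v)$, and the terms of \eqref{col} equal $Y(U-u_*,X)S_u(U,X,x)$. Applying \eqref{row} to the numerator and denominator of $\gamma$ gives \eqref{eqg}. In the same way, \eqref{col} gives \eqref{eqb}.

By \eqref{row}, $\pi_u$ is the probability that $u$ occupies a slot of color $a$, when bijections are drawn in proportion to their weights under $\T+(v,a,u-1)$. Raising the threshold from $u-1$ to $u$ multiplies the weights of exactly these bijections by $\kappa(v,u)$. It therefore multiplies the value by $1+(\kappa(v,u)-1)\pi_u$. The product over $u$ is \eqref{eqa}.
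\end{proof}

\paragraph{Algorithm for the Look-Ahead.} We truncate these identities after $r$ levels. The trivial ratios $\beta(U,X,x_*)$ and $\gamma(U,X,u_*)$ are always estimated by $1$.

\alg{Algorithm Look-Ahead}{
Level $0$: all estimates $\hat\alpha_0,\hat\beta_0,\hat\gamma_0$ equal $1$\\
Level $i\ge1$:\\
\ind Compute $\hat\alpha_i$ from \eqref{eqa}, using $\hat\alpha_{i-1}$ and $\hat\beta_{i-1}$\\
\ind Compute $\hat\gamma_i$ from \eqref{eqg}, using $\hat\alpha_i$ and $\hat\beta_{i-1}$\\
\ind Compute $\hat\beta_i$ from \eqref{eqb}, using $\hat\alpha_i$ and $\hat\gamma_i$\\
Each estimate is replaced by the nearest point of $[1/2,2]$ before it is used}

Passing from one level to the next removes at most three vertices. Hence the calls made below involve only instances of depth at most $h=3r+3$. If $|U_0|\le h$, we set all estimates to $1$. The number of calls and the bit lengths of the numbers are $n^{O(r)}$.

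\paragraph{Algorithm for Counting Colorings.} If $\bar C=0$, then $G$ has no proper coloring. Otherwise we use the following estimator.

\alg{Algorithm Colorings$(G,q)$}{
Draw a profile $s$ from $\nu$, and set $P\leftarrow\nu(s)$, $\varphi\leftarrow\emptyset$\\
For each non-final slot $x$, in order, do\\
\ind For $u\in U_0$ let $\hat S_u\leftarrow g_x(u)\,\hat\alpha_r(U_0-u,X_0-x,u,a(x))\,\hat\gamma_r(U_0,X_0-x,u)$, with $\T=\emptyset$\\
\ind If all $\hat S_u$ are zero, output $Z=0$ and stop\\
\ind Draw $u$ with probability $\hat S_u/\sum_w\hat S_w$, and multiply $P$ by this probability\\
\ind Set $\varphi(x)\leftarrow u$\\
Output $(s,\varphi)$ and $Z=\ext(\varphi)/(s!\,P)$}

For the analysis we treat $\ext(\varphi)$ as exact. In the proof of Theorem~\ref{main} it is approximated by Theorem~\ref{jsv}.

\begin{proposition}\label{unbiased}
For every graph $G$ we have $\E_{\mathcal A}[Z]=C$.
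\end{proposition}

\begin{proof}
All estimates are positive. So every pair $(s,\varphi)$ with $\varphi$ complete and $\ext(\varphi)>0$ is produced with positive probability $P$. It contributes $\ext(\varphi)/s!$ to the expectation, and these contributions sum to $\sum_sC_s=C$.
\end{proof}

\subsection{Counting and Sampling in Random Graphs}

Two results control the variance. The first concerns the choice of the profile, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{profiles}
Suppose that $|m-pN|\le n\log n$. Then the following hold, uniformly in $m$ and in regular $s$.
\begin{enumerate}
\item The profiles that are not regular have total $\nu$-probability $\exp(-\Omega(\log^2n))$.
\item $\bar C_s=\E[C_s]\exp(O(\log^2n))$.
\item $\E[C_s^2\mid m]\le(1+o(1))\bar C_s^2$.
\end{enumerate}
\end{lemma}

The second concerns a single stage. Call an incomplete prefix $\varphi$ with $\ext(\varphi)>0$ \emph{accurate} if the algorithm extends it to each longer prefix $\varphi'$ of the next stage with probability at least $(1-n^{-3/2})\,\ext(\varphi')/\ext(\varphi)$.

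\begin{theorem}\label{stage}
There is a negligible $\xi_0$ such that, for every regular profile and every incomplete prefix $\varphi$,
\[\E\bigl[\ext(\varphi)\,\one[\varphi\text{ is not accurate}]\bigr]\le\xi_0\,\E[\ext(\varphi)].\]
\end{theorem}

We prove this in Section~\ref{accuracy}. Call an outcome $(s,\varphi)$ of the algorithm \emph{good} if $s$ is regular, $\ext(\varphi)>0$, and all shorter initial segments of $\varphi$ are accurate. All other outcomes are \emph{bad}. The next proposition bounds the critical ratio $\E_{\mathcal A}[Z^2]/\E_{\mathcal A}[Z]^2$ after the bad outcomes are discarded.

\begin{proposition}\label{ratio}
There is $\xi=\exp(-\Omega(\log^2n))$ such that w.h.p.\ $G$ satisfies $C>0$,
\[\E_{\mathcal A}[Z\one_{\rm bad}]\le\xi C,\qquad\text{and}\qquad \E_{\mathcal A}[Z^2\one_{\rm good}]\le nC^2 .\]
\end{proposition}

\begin{proof}
W.h.p.\ $m$ is in the range of Lemma~\ref{profiles}. By Part 3 and the triangle inequality in $L^2$, the sum of $C_s$ over regular $s$ has conditional standard deviation $o(\bar C)$. By Part 1 its conditional mean is $(1-o(1))\bar C$. So w.h.p.\ $C\ge\bar C/2>0$.

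The quantity $\E_{\mathcal A}[Z\one_{\rm bad}]$ is the sum of $\ext(\varphi)/s!$ over the bad outcomes. By Part 1 and Markov's inequality, irregular profiles w.h.p.\ contribute at most $\exp(-\Omega(\log^2n))\bar C$. For a regular profile, classify the bad outcomes by an initial segment that is not accurate. The sum of $\ext$ over all prefixes of a given length is $s!\,C_s$. Hence Theorem~\ref{stage} bounds the expected contribution of the regular profiles by $n\xi_0\sum_{s\text{ regular}}\E[C_s]$. By Markov's inequality and Part 2, their contribution is w.h.p.\ a negligible multiple of $\bar C$. This proves the first bound.

For a good outcome, the stage probabilities telescope:
\[P\ge\nu(s)(1-n^{-3/2})^n\frac{\ext(\varphi)}{\ext(\emptyset)}\ge\frac{\nu(s)\,\ext(\varphi)}{2\,s!\,C_s}.\]
So $Z\le2C_s/\nu(s)$ on good outcomes, and
\[\E_{\mathcal A}[Z^2\one_{\rm good}]\le\sum_{s\text{ regular}}C_s\cdot\frac{2C_s}{\nu(s)}=2\bar C\sum_{s\text{ regular}}\frac{C_s^2}{\bar C_s}.\]
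By Part 3, the right side has conditional expectation at most $4\bar C^2$. It is therefore w.h.p.\ at most $n\bar C^2/4\le nC^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G$ satisfy Proposition~\ref{ratio}, and choose $c$ so that $n^{-c\log n}\ge\xi^{1/3}$. Put $\delta_1=\delta/10$. Run Algorithm Colorings independently $K=\lceil100n/\delta_1^2\rceil$ times. By Theorem~\ref{jsv}, we can compute all the outputs $Z_1,\dots,Z_K$ within factors $1\pm\delta_1$, with total failure probability at most $\delta_1$.

To count, output their mean. The mean of the $Z_i\one_{\rm good}$ has expectation in $[(1-\xi)C,C]$ and variance at most $\delta_1^2C^2/100$. The mean of the $Z_i\one_{\rm bad}$ has expectation at most $\xi C$. Chebyshev's and Markov's inequalities give the second assertion.

To sample, select one run with probability proportional to $Z_i$. Then complete its prefix by a nearly uniform perfect matching. Suppose first that the weights and the matching sampler are exact. For an outcome $o=(s,\varphi)$, let $P(o)$ be its probability, $w(o)=Z(o)/C$, and
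\[\mu(o)=P(o)w(o)=\frac{\ext(\varphi)}{s!\,C}.\]
A uniform completion of an outcome drawn from $\mu$ is a uniform proper coloring.

The other $K-1$ runs have total $w$-weight of mean $K-1$. So by Jensen's inequality, an outcome $o$ with $w(o)>0$ is selected with probability at least
\[KP(o)\frac{w(o)}{w(o)+K-1}\ge\mu(o)\Bigl(1-\frac{w(o)}K\Bigr).\]
The law of the selected outcome is therefore within total variation distance
\[\mu({\rm bad})+\frac1K\sum_{o\text{ good}}\mu(o)w(o)\le\xi+\frac nK\le\delta_1\]
of $\mu$. Using approximate weights and a matching sampler with error $\delta_1$ adds at most $5\delta_1$.
\end{proof}

\section{Accuracy of the Look-Ahead}\label{accuracy}

This section proves Theorem~\ref{stage}. Fix a regular profile and an incomplete prefix $\varphi$. All instances below have depth at most $h$. There are $n^{O(1)}$ of them, since a class has at most $2^k=n^{O(1)}$ subsets.

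At least $n/k$ classes are nonempty, and $X_0$ contains a slot of each. Put
\[j=\lceil25/\epsilon\rceil+1,\qquad L=\Bigl\lfloor\frac n{2jk}\Bigr\rfloor,\qquad\Lambda=b^{k+h}=O(n^{1-\epsilon/4}).\]
Every instance has $|U|\ge L$, every weight $g_x(u)$ is at most $\Lambda$, and
\begin{equation}\label{small}
2k^2\Lambda/L\le\eta^4n^{-\epsilon/25}.
\end{equation}

\subsection{The Planted Distribution}

Since $\E[Y_0]=1$, the formula ${\Pr}^*[\mathcal E]=\E[Y_0\one_{\mathcal E}]$ defines a probability distribution on graphs. Under it, $Y_0>0$ almost surely. We say that an event is \emph{typical} if its complement has negligible ${\Pr}^*$-probability. All our bounds are uniform in the profile and the prefix. An intersection of polynomially many typical events is therefore typical.

\begin{lemma}\label{plant}
The following assertions hold.
\begin{enumerate}
\item If $F\ge0$ is a random variable and $t>0$, then ${\Pr}^*[F>tY_0]\le\E[F]/t$.
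\item Let $v\in U_0$. Suppose that in $\mathcal G(n,p)$ an event $\mathcal E$ has conditional probability at most $\zeta$, whatever the status of the pairs not containing $v$. Then ${\Pr}^*[\mathcal E]\le n\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from $Y_0\one[F>tY_0]\le F/t$. For Part 2, write $Y_0=\avg_\sigma\omega(\sigma)$. At most $k$ factors of $\omega(\sigma)$ involve $v$, and their product is at most $b^k\le n$. The other factors do not depend on the pairs at $v$, and their product has mean $1$. Hence $\E[\omega(\sigma)\one_{\mathcal E}]\le n\zeta$.
\end{proof}

Part 2 allows us to treat the edges at any one unused vertex as fresh.

\subsection{A First Approximation}

We first show that all instances have nearly the same value. Two instances $I=(U,X^\circ+x,\T)$ and $I'=(U,X^\circ+x',\T')$ are \emph{adjacent} if each slot of $X^\circ$ is tilted by the same vertices, with the same thresholds, in both. We allow $x=x'$.

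\begin{lemma}\label{adj}
Typically, all adjacent instances $I,I'$ satisfy
\[|Y(I)-Y(I')|=O(\eta)\,\bigl(Y(I)+Y(I')+Y_0\bigr).\]
\end{lemma}

\begin{proof}
We pass from $I$ to $I'$ by shifting vertices along a path of slots. Fix disjoint sets $Q_1,\dots,Q_j\subseteq X^\circ$ of size $L$. Choose them so that their $jL$ slots have distinct colors, all different from $a(x)$ and $a(x')$.

Let $\sigma$ be a bijection of $I$. For a slot $y\in Q_1\cup\dots\cup Q_j\cup\{x,x'\}$, let
\[M(w,y)=g_y(w)\prod_{\substack{z\in X^\circ-y\\ a(z)=a(y)}}\kappa(w,\sigma z)\]
be the weight of placing the vertex $w$ in $y$. Here $g_x$ is taken in $I$ and $g_{x'}$ in $I'$; these are treated as different functions even when $x=x'$. Define
\[D(\sigma)=\avg_{y_1\in Q_1,\dots,y_j\in Q_j}M(\sigma x,y_1)\,M(\sigma y_1,y_2)\cdots M(\sigma y_{j-1},y_j)\,M(\sigma y_j,x').\]
For bijections $\sigma'$ of $I'$, define $D'(\sigma')$ in the same way, going from $x'$ through $Q_j,\dots,Q_1$ to $x$.

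For fixed $y_1,\dots,y_j$, move the occupant of each slot in the sequence $x,y_1,\dots,y_j$ to the next slot, and the last occupant to $x'$. This is a one-to-one correspondence $\sigma\mapsto\sigma'$. It changes none of the vertices $\sigma z$ that appear in the factors $M(\cdot,x)$, $M(\cdot,y_i)$ and $M(\cdot,x')$.

Now multiply $\omega(\sigma)$ by the corresponding term of $D(\sigma)$. The result is the weight of the unmoved vertices, times the weights of each moved vertex in both its old and its new slot. Multiplying the weight $\omega'(\sigma')$ in $I'$ by the corresponding term of $D'(\sigma')$ gives the same product. Therefore
\begin{equation}\label{flow}
\avg_\sigma\omega(\sigma)D(\sigma)=\avg_{\sigma'}\omega'(\sigma')D'(\sigma').
\end{equation}

We next fix $\sigma$ and show that $D(\sigma)$ is concentrated. Each variable $M(\sigma y',y)$ occurring in $D(\sigma)$ has $a(y')\ne a(y)$. It involves only pairs that join $\sigma y'$ to a vertex attached to the class of $y$. Such a vertex is a vertex of $\varphi$, a tilt vertex, or some $\sigma z$ with $z\notin Q_1\cup\dots\cup Q_j\cup\{x\}$. Each of these is attached to only one of the slots $y\in Q_1\cup\dots\cup Q_j\cup\{x'\}$. For tilt vertices this holds because a tilt acts on one color, and $I$ and $I'$ agree on $X^\circ$.

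Consequently, different variables $M(\sigma y',y)$ involve disjoint sets of pairs, and none of these pairs occurs in $\omega(\sigma)$. So the variables are independent of one another and of $\omega(\sigma)$. They have mean $1$ and lie in $[0,\Lambda]$.

Put $f_1(y)=M(\sigma x,y)$ for $y\in Q_1$, and
\[f_i(y)=\avg_{y'\in Q_{i-1}}f_{i-1}(y')M(\sigma y',y)\qquad(y\in Q_i).\]
Let $F_1=\Lambda$ and $F_i=\max\{4,\,2n^{-\epsilon/25}F_{i-1}\}$. Then $F_i\le\Lambda$ for all $i$, and $F_j=4$. We claim that, except with negligible probability,
\[\max f_i\le F_i\qquad\text{and}\qquad|\avg f_i-1|\le2i\eta\qquad(1\le i\le j).\]
For $i=1$ this follows from Lemma~\ref{bern} and \eqref{small}.

For the inductive step, condition on $f_{i-1}$. Each $f_i(y)$ is a sum of independent terms of size at most $F_{i-1}\Lambda/L$, with total mean at most $2$. Lemma~\ref{bern} with $A=F_i/2$ gives $f_i(y)\le F_i$. Likewise, $\avg f_i$ is a sum of $L^2$ independent terms of size at most $(\Lambda/L)^2$, with total mean $\avg f_{i-1}$. Lemma~\ref{bern} with $A=2$ proves the claim.

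Finally, $D(\sigma)=\avg_{y\in Q_j}f_j(y)M(\sigma y,x')$ has terms of size at most $4\Lambda/L$. One more application of Lemma~\ref{bern} shows that $|D(\sigma)-1|\le2(j+1)\eta$, except with negligible probability.

Let $F=\avg_\sigma\omega(\sigma)\one[|D(\sigma)-1|>2(j+1)\eta]$. By independence, $\E[F]$ is negligible. By Lemma~\ref{plant}, typically $\Lambda^{j+1}F\le\eta Y_0$. Since $0\le D\le\Lambda^{j+1}$, the left side of \eqref{flow} then equals $(1+O(\eta))Y(I)+O(\eta)Y_0$. The same argument applies to the right side.
\end{proof}

\begin{proposition}\label{crude}
Typically, $Y_0>0$ and every instance $I=(U,X,\T)$ satisfies
\[Y(I)=(1+O(\rho))Y_0\qquad\text{and}\qquad\Bigl|\avg_{x\in X}g_x(v)-1\Bigr|\le\eta\quad\text{for all }v\in U .\]
\end{proposition}

\begin{proof}
Group the terms of $\avg_xg_x(v)$ by color. The groups depend on disjoint sets of pairs containing $v$, and each contributes at most $k\Lambda/L$. Lemma~\ref{bern} and Part 2 of Lemma~\ref{plant} give the second assertion.

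Any two instances $I,I'$ with the same vertex set are joined by a chain of $O(\log n)$ adjacent instances. First remove the tilts one slot at a time, then exchange at most $h$ slots, and then add the new tilts. By Lemma~\ref{adj},
\begin{equation}\label{chain}
Y(I')=(1+O(\eta\log n))Y(I)+O(\eta\log n)Y_0 .
\end{equation}

We prove the first assertion by induction on the depth. The only instance of depth $0$ has value $Y_0$. Let $I$ have vertex set $U$ and positive depth. Choose $v\in U_0\setminus U$ and an instance $J$ without tilts on $U+v$. Expand $Y(J)$ by \eqref{row}. Every instance on the right has vertex set $U$, so \eqref{chain} and the second assertion give
\[Y(J)=(1+O(\eta\log n))Y(I)+O(\eta\log n)Y_0 .\]
The induction hypothesis applies to $J$. Since the depth is bounded and $\eta\log n\le\rho$, the assertion follows.
\end{proof}

\subsection{Contraction of the Errors}

Put $e_i=\rho^{(i+1)/2}$, so that $e_r\le n^{-2}$. The set of calls made by Algorithm Look-Ahead does not depend on $G$.

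\begin{proposition}\label{contract}
Typically, every estimate of level $i\le r$ computed in the current stage is within $e_i$ of the ratio that it estimates.
\end{proposition}

\begin{proof}
We first specify two families of typical events.

\medskip\noindent\textbf{Events for $\alpha$.} Consider a call $\hat\alpha_i(U,X,v,a)$ with $i\ge1$. Let $\hat\pi_u$ be its estimate of $\pi_u$, and put
\[\bar g_u=\frac1{|X|}\sum_{x\in X,\ a(x)=a}g_x(u).\]
Define $d_u=\hat\pi_u-\pi_u$ if $|\hat\pi_u-\pi_u|\le e_{i-1}\bar g_u\log n$, and $d_u=0$ otherwise.

Fix all pairs not containing $v$. This determines every $\bar g_u$. Both $\pi_u$ and $\hat\pi_u$ are evaluated with the tilt $(v,a,u-1)$, so $d_u$ depends only on the variables $\kappa(v,u')$ with $u'<u$. Thus the terms $(\kappa(v,u)-1)d_u$ form a martingale difference sequence. By Azuma's inequality and Part 2 of Lemma~\ref{plant}, typically
\begin{equation}\label{azuma}
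\Bigl|\sum_{u\in U}(\kappa(v,u)-1)d_u\Bigr|\le\eta^{-1}e_{i-1}\log n\,\Bigl(\sum_{u\in U}\bar g_u^2\Bigr)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Events for $\gamma$.} Consider a call $\hat\gamma_i(U,X,u)$ with $i\ge1$ and $u\ne u_*$. Let $w\in\{u,u_*\}$, and put
\[\theta_x=\hat\beta_{i-1}(U',X,x)-\beta(U',X,x).\]
These errors do not depend on the pairs containing $w$. Fix all other pairs, and group the slots by color as in Proposition~\ref{crude}. Lemma~\ref{bern} with $A=\max_x|\theta_x|$ and Part 2 of Lemma~\ref{plant} show that typically
\begin{equation}\label{fresh}
\Bigl|\avg_{x\in X}(g_x(w)-1)\theta_x\Bigr|\le\eta\max_x|\theta_x| .
\end{equation}

\medskip
Assume from now on that Proposition~\ref{crude}, \eqref{azuma} and \eqref{fresh} hold for all calls. The rest of the proof is deterministic. Every true ratio is $1+O(\rho)$, so the claim holds at level $0$. Also, truncation to $[1/2,2]$ cannot increase an error. Suppose that the claim holds at level $i-1$, and write $e=e_{i-1}$. We show that all errors at level $i$ are $O(\rho e)$, which is at most $e_i$.

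\medskip\noindent\textbf{Case 1: Estimates of $\alpha$.} The tilt $(v,a,u-1)$ does not affect the weights $g_x(u)$. By Proposition~\ref{crude}, the denominator of $\pi_u$ is $(1+O(\rho))|X|$, and hence $\pi_u\le2\bar g_u$. Every term in $\pi_u$ is nonnegative and is estimated with relative error $O(e)$. So $|\hat\pi_u-\pi_u|=O(e\bar g_u)$. In particular, $d_u=\hat\pi_u-\pi_u$ for all $u$.

By \eqref{col} and Proposition~\ref{crude}, $\avg_{u\in U}g_x(u)=1+O(\rho)$ for each $x\in X$. Therefore $\sum_u\bar g_u\le2k$. Since $\bar g_u\le k\Lambda/L$, inequality \eqref{small} gives $\sum_u\bar g_u^2\le\eta^4$.

Now take logarithms in \eqref{eqa}. Before truncation,
\[\log\hat\alpha_i-\log\alpha=\sum_u(\kappa(v,u)-1)d_u+O\Bigl(e\sum_u\bar g_u^2\Bigr).\]
By \eqref{azuma}, this is $O(\eta e\log n)=O(\rho e)$.

\medskip\noindent\textbf{Case 2: Estimates of $\gamma$.} For $w\in\{u,u_*\}$ put $\Sigma(w)=\avg_xR_x(U',X,w)$, and let $\hat\Sigma(w)$ be its estimate. By Proposition~\ref{crude}, $\Sigma(w)=1+O(\rho)$. Write $\alpha_x$ and $\beta_x$ for the two ratios in $R_x(U',X,w)$, and $\hat\alpha_x,\hat\beta_x$ for their estimates. Then
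\begin{align*}
\hat\Sigma(w)-\Sigma(w)={}&\avg_xg_x(w)(\hat\alpha_x-\alpha_x)\hat\beta_x+\avg_xg_x(w)(\alpha_x-1)\theta_x\\
&+\avg_x(g_x(w)-1)\theta_x+\avg_x\theta_x .
\end{align*}
The first three terms are $O(\rho e)$, by Case 1, Proposition~\ref{crude} and \eqref{fresh}, respectively. The last term, which we call $\bar\theta$, can be as large as $e$. However, it is the same for both choices of $w$. Hence, before truncation,
\[\hat\gamma_i-\gamma=\frac{\Sigma(u_*)+\bar\theta}{\Sigma(u)+\bar\theta}-\frac{\Sigma(u_*)}{\Sigma(u)}+O(\rho e)=\frac{\bar\theta\,(\Sigma(u)-\Sigma(u_*))}{\Sigma(u)(\Sigma(u)+\bar\theta)}+O(\rho e)=O(\rho e).\]

\medskip\noindent\textbf{Case 3: Estimates of $\beta$.} Both sums in \eqref{eqb} are positive and have nonnegative terms. By Cases 1 and 2, each term is estimated with relative error $O(\rho e)$. The same then holds for the quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stage}]
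Let $\mathcal E$ be the event that the conclusions of Propositions~\ref{crude} and~\ref{contract} hold. Let $x$ be the next slot. Suppose that $\varphi$ is proper and $\mathcal E$ holds. By \eqref{col}, the number of proper bijections that extend $\varphi$ and put $u$ in $x$ is proportional to $S_u(U_0,X_0-x,x)$. The algorithm estimates each of these numbers within a factor $1+O(n^{-2})$. So $\varphi$ is accurate.

Both $\mathcal E$ and $Y_0$ depend only on pairs that meet $U_0$, while the properness of $\varphi$ depends only on the other pairs. By \eqref{root},
\[\E\bigl[\ext(\varphi)\one[\varphi\text{ is not accurate}]\bigr]\le\E[\ext(\varphi)]\cdot\E[Y_0\one_{\mathcal E^c}]=\E[\ext(\varphi)]\cdot{\Pr}^*[\mathcal E^c].\]
The last factor is negligible.
\end{proof}

\section{Conclusions and Open Problems}\label{concl}

For dense random graphs, a nearly uniform coloring can be sampled with asymptotically as few colors as the best known polynomial-time algorithms need to find any coloring. Three questions remain.

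The first is to remove the restriction on $\delta$. It arises from the colorings that have a class larger than $k$, which our analysis discards. The second is to treat edge probabilities between the constant-degree case of \cite{gz} and the dense case. When the classes have polynomial size, the chain used in \eqref{chain} becomes too long. The third is to find a simpler algorithm. Our exponent is large and grows as $\epsilon\to0$, and it would be interesting to know whether the Glauber dynamics, suitably started, works in the same range.

\appendix
\section{Proof of Lemma~\ref{profiles}}\label{app}

Put $\lambda=N/(N-m)=b(1+O(\log n/n))$ and $f(t)=(N-m)_t/(N)_t$. Then $\bar C_s=(n!/s!)f(T(s))$, and $f(t+1)\le f(t)/\lambda$ for $t<N$.

\paragraph{Part 1.} An irregular profile has a class of size $s_a>k$. It also has a class of size
\[s_{a'}\le n/q\le(1-\epsilon/2)\log_bn .\]
Let $t=\lfloor(\epsilon/8)\log_bn\rfloor$, so that $s_a-s_{a'}\ge2t$. Form $s'$ by moving $t$ slots from $a$ to $a'$. Then $s'!\le s!$ and
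\[T(s)-T(s')=t(s_a-s_{a'}-t)\ge t^2 .\]
Hence $\bar C_s\le\lambda^{-t^2}\bar C_{s'}$. Each $s'$ arises from at most $q^2\le4n^2$ profiles, so the irregular profiles have $\nu$-probability at most $4n^2\lambda^{-t^2}$.

\paragraph{Part 2.} Let $s$ be regular and $T=T(s)\le nk/2$. For $t\le2T$, expanding the logarithms of the factors of $f$ gives
\begin{equation}\label{logf}
\log f(t)=-t\log\lambda-\frac{(\lambda-1)t^2}{2N}+o(1).
\end{equation}
Since $\E[C_s]=(n!/s!)b^{-T}$, Part 2 follows.

\paragraph{Part 3.} Choose two independent uniform colorings with profile $s$, not necessarily proper. Let $W$ be the number of pairs that are monochromatic in both, and let $\E'$ denote expectation over this choice. By \eqref{logf} and the inequality $(2T-W)^2\ge4T^2-4TW$,
\[\frac{\E[C_s^2\mid m]}{\bar C_s^2}=\E'\frac{f(2T-W)}{f(T)^2}\le(1+o(1))\,e^{-(\lambda-1)T^2/N}\,\E'[\tau^W],\qquad\tau=\lambda e^{2(\lambda-1)T/N}.\]
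We have $(\tau-\lambda)T^2/N=O(k^3/n)$. It therefore suffices to prove that
\begin{equation}\label{goal}
\E'[\tau^W]\le(1+o(1))\,e^{(\tau-1)T^2/N}.
\end{equation}

For a set $F$ of pairs, let $P(F)$ be the probability that all pairs in $F$ are monochromatic in one random coloring. Expanding $\tau^W=(1+(\tau-1))^W$ gives
\[\E'[\tau^W]=\sum_F(\tau-1)^{|F|}P(F)^2 .\]
Put $\Gamma_i=\sum_a(s_a)_i$. Then $\Gamma_2=2T$ and $\Gamma_i\le nk^{i-1}$, while $\Gamma_i=0$ for $i>k$. If the nontrivial components of $F$ have orders $i_1,i_2,\dots$ with sum $\ell$, then $P(F)\le\Gamma_{i_1}\Gamma_{i_2}\cdots/(n)_\ell$.

Let $c_i$ be the sum of $(\tau-1)^{|F|}$ over the connected graphs $F$ on $i$ labeled vertices. Then $c_2=\tau-1$ and $c_i\le\tau^{\binom i2}$. Grouping the sets $F$ by the vertex sets of their components, we obtain
\[\E'[\tau^W]\le\sum_{\ell\le n}\frac{n^\ell}{(n)_\ell}\,[z^\ell]\Phi(z),\qquad\Phi(z)=\exp\Bigl(\sum_{2\le i\le k}A_iz^i\Bigr),\qquad A_i=\frac{c_i\Gamma_i^2}{i!\,n^i}.\]

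Here $A_2\le(\tau-1)T^2/N=O(k^2)$, and $A_3+A_4=O(k^6/n)$. For $5\le i\le k$ we have $\tau^{(i-1)/2}\le n^{1/2}$, and so $A_i\le n^2(k^2n^{-1/2})^i$. Thus $\sum_{i\ge3}6^iA_i=o(1)$.

For $\ell\le n^{1/3}$ we have $n^\ell/(n)_\ell=1+o(1)$. These terms contribute at most $(1+o(1))\Phi(1)=(1+o(1))e^{A_2}$. For larger $\ell$ we use $n^\ell/(n)_\ell\le3^\ell$. Those terms contribute at most $2^{-n^{1/3}}\Phi(6)=o(1)$. This proves \eqref{goal}. \qed

\end{document}
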